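\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[hmargin=3.2cm,foot=0.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcounter{mt}
\renewcommand{\themt}{\Alph{mt}}
\newtheorem{MainTheorem}[mt]{Theorem}
\newtheorem{MainCorollary}[mt]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\convexbodies}{\mathcal{K}^n}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\SL}{SL}

\title{Rogers--Shephard Inequalities for Difference Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it MSC classification}: 52A40, 26B25, 94A17.}

\begin{document}

\begin{abstract}
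We prove that $h(X-Y)\le h(X)+n\log 2$ for independent copies $X,Y$ of a log-concave random vector in $\RR^n$, with equality precisely for affine images of products of exponential distributions. This confirms the entropic Rogers--Shephard conjecture of Madiman and Kontoyiannis. The result extends to unbalanced and higher-order differences and to all R\'enyi entropies of order at least one, and the proof yields a sharp reverse form of Young's convolution inequality. We also show that every convex body contains a centrally symmetric convex body with at least $(16/27)^n$ times its volume.
\end{abstract}

\maketitle

\section{Introduction}

Let $\convexbodies$ be the set of compact convex subsets of $\RR^n$ with non-empty interior. The difference body of $K\in\convexbodies$ is $\mathrm DK=K+(-K)$, and its difference body of order $m\ge1$ is
\[
 \mathrm D^mK=\{(x_1-x_0,\dots,x_m-x_0):x_0,\dots,x_m\in K\}\subset(\RR^n)^m .
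\]
Their volumes satisfy the following inequality, due to Rogers and Shephard for $m=1$ and to Schneider in general.

\begin{theorem}[\cite{RS,Sch70}]\label{thm:RS}
If $K\in\convexbodies$, then $\vol_{nm}(\mathrm D^mK)\le\binom{nm+n}{n}\vol_n(K)^m$, with equality if and only if $K$ is a simplex.
\end{theorem}

Unbalanced versions, which concern $\lambda K+(1-\lambda)(-K)$ and are related to Godbersen's conjecture, have been studied intensively; see \cite{FK,KM} and the references there.

Ludwig \cite{Lud} characterized $\mathrm D$ as an $\SL(n,\RR)$-equivariant valuation. Hofst\"atter and Knoerr \cite{HK} obtained the corresponding classification for finite convex functions $\varphi$ on $\RR^n$. Up to a constant, the continuous equivariant valuations that are unchanged by the addition of affine functions are superpositions of dilations. The basic examples are
\begin{equation}\label{eq:Psi}
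 \Psi_s(\varphi)[y]=\sum_{j=1}^k\big(\varphi(s_jy)-\varphi(0)\big),\qquad s_1+\dots+s_k=0,
\end{equation}
and $s=(1,-1)$ gives the difference function map.

To ask for an analogue of Theorem~\ref{thm:RS} one has to attach a volume to $\varphi$. One possibility is $\int e^{-\varphi^*}$, where $\varphi^*$ is the Legendre transform. For this choice the sharp inequality was found by Colesanti \cite{Col}. The other possibility is to read $\varphi$ as the cumulant generating function $\Lambda_X(y)=\log\EE e^{\langle y,X\rangle}$ of a random vector $X$. Adding a linear function to $\varphi$ then means translating $X$. Moreover, $\Psi_s(\Lambda_X)$ is the cumulant generating function of $\sum_js_jX_j$, where the $X_j$ are independent copies of $X$. The role of the volume is played by $e^{h(X)}$, where
\[
 h(X)=h_1(X)=-\int f\log f,\qquad h_p(X)=\frac1{1-p}\log\int f^p\quad(p>0,\ p\ne1)
\]
are the Shannon and R\'enyi entropies of a vector with density $f$. If $X$ is uniform on $K$, all of them equal $\log\vol_n(K)$.

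In this setting the Rogers--Shephard inequality is a conjecture of Madiman and Kontoyiannis \cite{MK} (see also the survey \cite{MMX}): if $X,Y$ are independent with the same log-concave density on $\RR^n$, then
\begin{equation}\label{eq:MK}
 h(X-Y)\le h(X)+n\log2 .
\end{equation}
The bound with $n$ in place of $n\log 2$ goes back to Bobkov and Madiman \cite{BM}. Melbourne and Tkocz \cite{MT} proved the analogue of \eqref{eq:MK} for $h_p$ with $p\ge2$.

Our first main result establishes \eqref{eq:MK}, together with its unbalanced and higher-order forms, and determines the extremals. We call a function on $\RR^n$ \emph{simplicial exponential} if it arises from $e^{-(x_1+\dots+x_n)}\mathbf 1_{[0,\infty)^n}$ by an invertible affine change of variables and multiplication by a positive constant. Functions that agree almost everywhere are identified.

\begin{MainTheorem}\label{mthm:entropy}
Let $X_0,\dots,X_m$, $m\ge1$, be independent random vectors in $\RR^n$ with the same log-concave density $f$, let $a_0,\dots,a_m>0$, and put
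\[
 Z=(a_1X_1-a_0X_0,\dots,a_mX_m-a_0X_0).
\]
Then, for every $1\le p<\infty$,
\begin{equation}\label{eq:entropy}
 h_p(Z)\le m\,h_p(X_0)+n\log\Big(a_0\cdots a_m\sum_{i=0}^m\frac1{a_i}\Big).
\end{equation}
Equality holds if and only if $f$ is simplicial exponential.
\end{MainTheorem}

For $m=1$ this reads $h_p(aX-bY)\le h_p(X)+n\log(a+b)$. We deduce in Corollary~\ref{cor:linear} an entropy bound for each of the maps \eqref{eq:Psi}.

The classical proof of Theorem~\ref{thm:RS} compares the covariogram along each ray with its value at the origin. For a density $f$, that value is $\int f^2$, which explains why this argument is sharp only from order $p=2$ on. We add the dilation parameter of the perspective function to the variables, a device used by Fradelizi, Madiman and Wang \cite{FMW} to study the integrals $\int f^t$. In the enlarged space the rays may start at a point where the value is $\int f^t$, for a $t$ of our choice. Taking $t=1$ gives Theorem~\ref{mthm:entropy}. A different choice gives our second main result, a reverse form of Young's convolution inequality. Put
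\[
 g_m(z)=\int_{\RR^n}f(x)f(x+z_1)\cdots f(x+z_m)\,dx,\qquad
 C_{m,p}=\frac{p^p(m+1)^{m+1}}{(m+p)^{m+p}}.
\]

\begin{MainTheorem}\label{mthm:young}
Let $f$ be log-concave on $\RR^n$ with $0<\int f<\infty$, let $m\ge1$ and $p>1$, and set $q=\frac{p(m+1)}{m+p}$. Then
\begin{equation}\label{eq:young}
 \int_{(\RR^n)^m}g_m^p\ge C_{m,p}^n\Big(\int_{\RR^n}f^q\Big)^{m+p}.
\end{equation}
For $0<p<1$ the opposite inequality holds. In both cases there is equality if and only if $f$ is simplicial exponential.
\end{MainTheorem}

For $m=1$ and $p>1$, the sharp Young inequality \cite{Bec,BL} bounds the left-hand side of \eqref{eq:young} from above by the same expression with $C_{1,p}^{n/2}$ in place of $C_{1,p}^n$. Thus the optimal constant for the lower bound is the square of the one for the upper bound.

Theorem~\ref{mthm:young} also settles the exponential order of the constant for R\'enyi entropies with $p<1$, and it gives sharp lower bounds for the Gowers norms
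\[
 \|f\|_{U^k}^{2^k}=\int_{(\RR^n)^{k+1}}\prod_{\omega\in\{0,1\}^k}f(x+\omega_1y_1+\dots+\omega_ky_k)\,dx\,dy_1\cdots dy_k .
\]

\begin{MainCorollary}\label{mcor:young}
Let $f$ be a log-concave probability density on $\RR^n$.
\begin{enumerate}
\item[(i)] If $0<p<1$ and $Z$ is as in Theorem~\ref{mthm:entropy} with all $a_i=1$, then
\[
 h_p(Z)\le m\,h_p(X_0)+\frac n{1-p}\log C_{m,p}.
\]
No smaller constant than $C_{m,p}$ works in all dimensions.
\item[(ii)] If $k\ge2$ and $p_k=2^k/(k+1)$, then
\[
 \|f\|_{U^k}^{2^k}\ge\Big(\frac{4^k}{(k+1)^{k+1}}\Big)^n\|f\|_{p_k}^{2^k},
\]
with equality if and only if $f$ is simplicial exponential.
\end{enumerate}
\end{MainCorollary}

Part (ii) reverses an inequality of Eisner and Tao \cite{ET}, whose extremals are Gaussians.

\medskip

By Plancherel's theorem, the densities of $X-Y$ and $X+Y$ have the same $L^2$-norm. The case $p=2$ therefore carries information about sums, and hence about centrally symmetric subsets of a convex body. Recall the K\"ovner--Besicovitch measure of symmetry
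\[
 \Delta(K)=\max_{z\in\RR^n}\frac{\vol_n(K\cap(z-K))}{\vol_n(K)} .
\]
It is conjectured to be smallest for simplices, where it equals $(2/e+o(1))^n$; see \cite{FR,Gru}. Stein \cite{Ste} showed that $\Delta(K)\ge2^{-n}$, and Milman and Pajor \cite{MP} obtained the same bound for the reflection in the centroid. Huang, Slomka, Tkocz and Vritsiou \cite{HSTV} gained a factor $e^{c\sqrt n}$. The work of Campos, van Hintum, Morris and Tiba \cite{CHMT}, combined with the solution of the slicing problem \cite{KL}, gives $\Delta(K)\ge(\frac12+c)^n$ for a small absolute constant $c>0$. We raise the base to $16/27=0.592\ldots$, by an argument that does not use slicing.

\begin{MainTheorem}\label{mthm:symmetry}
If $K,L\in\convexbodies$, then
\begin{equation}\label{eq:twobodies}
 \max_{z}\vol_n(K\cap(z-L))\ge\frac{\binom{2n}n}{\binom{3n}n}\,\max_z\vol_n(K\cap(z+L)).
\end{equation}
In particular, $\Delta(K)\ge(16/27)^n$. If the centroid of $K$ is the origin, then
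\begin{equation}\label{eq:centroid}
 \vol_n(K\cap(-K))\ge\frac1{3n}\Big(\frac{16}{27}\Big)^n\vol_n(K).
\end{equation}
\end{MainTheorem}

We do not reach the conjectured base $2/e=0.735\ldots$, and we do not claim that the constants in Theorem~\ref{mthm:symmetry} are sharp. The theorem has the following consequence for the projection body $\Pi K$, whose support function at a unit vector $u$ is $\vol_{n-1}(K|u^\perp)$.

\begin{MainCorollary}\label{mcor:projection}
If $n\ge2$ and $K,L\in\convexbodies$ satisfy $\Pi K=\Pi L$, then
\[
 \vol_n(L)\le\Big(\frac{27}{16}\Big)^{n/(n-1)}\vol_n(K).
\]
\end{MainCorollary}

\section{Background material}

This section collects the facts on log-concave functions that we use. General references are \cite{Roc,Sch14}.

Throughout, $f=e^{-V}$, where $V:\RR^n\to(-\infty,\infty]$ is convex and lower semi-continuous, and $0<\int f<\infty$. Every log-concave function with positive finite integral agrees almost everywhere with such an $f$. The interior $D$ of $\dom V=\{V<\infty\}$ is non-empty, and $V(x)\ge\alpha|x|-\beta$ for some $\alpha>0$ and $\beta\in\RR$. Hence $V$ attains its minimum, all positive powers of $f$ are integrable, and a log-concave density has finite entropies. If two such functions $V$ agree almost everywhere, then they agree everywhere \cite[Cor.~7.3.4]{Roc}.

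We need Pr\'ekopa's theorem and the equality case of the Pr\'ekopa--Leindler inequality, which is due to Dubuc.

\begin{theorem}[\cite{Pre,Dub}]\label{thm:PL}
\leavevmode
\begin{enumerate}
\item[(i)] If $\Omega\subset\RR^k$ is convex and $W:\RR^n\times\Omega\to(-\infty,\infty]$ is convex, then $w\mapsto\log\int e^{-W(x,w)}dx$ is concave on $\Omega$.
\item[(ii)] Let $u_0,u_{1/2},u_1\ge0$ have positive finite integrals, and suppose that $u_{1/2}(\frac{x+y}2)^2\ge u_0(x)u_1(y)$ for all $x,y\in\RR^n$. If $(\int u_{1/2})^2=\int u_0\int u_1$, then $u_1=c\,u_0(\cdot-v)$ almost everywhere, for some $c>0$ and $v\in\RR^n$.
\end{enumerate}
\end{theorem}

The \emph{perspective} of $V$ is the function $\widehat V(x,b)=b\,V(x/b)$, which is convex on $\RR^n\times(0,\infty)$. For $a,b>0$,
\begin{equation}\label{eq:Phi}
 \int_{\RR^n}e^{-\widehat V(x,b)/a}\,dx=a^n\,\Phi(b/a),\qquad\text{where}\quad\Phi(t)=t^n\int_{\RR^n}f^t .
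\end{equation}
By Theorem~\ref{thm:PL}(i), $\Phi$ is log-concave on $(0,\infty)$, as observed in \cite{FMW}. If $f$ is the density of $X$, then
\begin{equation}\label{eq:Phiprime}
 \Phi(1)=1,\qquad(\log\Phi)'(1)=n-h(X).
\end{equation}

Simplicial cones will be recognized by Yudin's theorem, which says that finite-dimensional closed lattice cones are simplicial.

\begin{theorem}[see \cite{AT}]\label{thm:yudin}
Let $C\subset\RR^n$ be a closed convex cone with non-empty interior that contains no line. If $C\cap(C-u)$ is a translate of $C$ for every $u\in\RR^n$, then $C$ is generated by a basis of $\RR^n$.
\end{theorem}

\section{Preparations}

In this section we introduce a concave function of one variable for each point $z\in(\RR^n)^m$. We compute the integral of its exponential over $z$, and we show that all of these functions can be affine only if $f$ is simplicial exponential.

Fix $m\ge1$ and $a_0,\dots,a_m>0$, and set
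\[
 \sigma=\Big(\sum_{i=0}^m\frac1{a_i}\Big)^{-1},\qquad\lambda_i=\frac\sigma{a_i},\qquad A=\frac{a_0\cdots a_m}\sigma .
\]
Then $0<\lambda_i<1$ and $\sum_i\lambda_i=1$. For $z=(z_1,\dots,z_m)\in(\RR^n)^m$ we put $z_0=0$ and
\[
 g(z)=(a_0\cdots a_m)^{-n}\int_{\RR^n}\prod_{i=0}^mf\Big(\frac{x+z_i}{a_i}\Big)\,dx,\qquad G=\{g>0\}.
\]
If $\int f=1$, then $g$ is the density of the vector $Z$ in Theorem~\ref{mthm:entropy}. For $b\in(0,\infty)^{m+1}$ let
\[
 F(b,z)=\log\int_{\RR^n}\exp\Big(-\sum_{i=0}^m\frac{\widehat V(x+z_i,b_i)}{a_i}\Big)\,dx-n\log(a_0\cdots a_m).
\]
By Theorem~\ref{thm:PL}(i), $F$ is jointly concave in $(b,z)$, with values in $[-\infty,\infty)$. It is finite exactly when $\bigcap_i(b_iD-z_i)\ne\emptyset$. This condition defines an open convex set, on which $F$ is therefore continuous.

Now fix $t>0$ with $t\lambda_i<1$ for all $i$. For $s\ge0$ define
\[
 t_i(s)=t\lambda_i+s(1-t\lambda_i),\qquad b_i(s)=a_it_i(s),\qquad\gamma_z(s)=F(b(s),sz).
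\]
Thus $\gamma_z$ is the restriction of $F$ to the ray that starts at $((t\sigma,\dots,t\sigma),0)$ and passes through $(a,z)$ at $s=1$.

\begin{lemma}\label{lem:rays}
Each $\gamma_z$ is concave on $[0,\infty)$, with $e^{\gamma_z(0)}=A^{-n}\Phi(t)$ and $e^{\gamma_z(1)}=g(z)$. Moreover,
\begin{equation}\label{eq:mass}
 \int_{(\RR^n)^m}e^{\gamma_z(s)}\,dz=s^{-nm}\prod_{i=0}^m\Phi(t_i(s)),\qquad s>0 .
\end{equation}
\end{lemma}

\begin{proof}
Concavity is inherited from $F$, and the value at $s=1$ follows from the definitions. At $s=0$ the integrand in $F$ is $e^{-\widehat V(x,t\sigma)/\sigma}$, whose integral is $\sigma^n\Phi(t)$ by \eqref{eq:Phi}. For \eqref{eq:mass}, substitute $x_i=x+sz_i$, $i=0,\dots,m$. This produces the factor $s^{-nm}$ and splits the integral into $m+1$ integrals of the form \eqref{eq:Phi}.
\end{proof}

The next proposition covers all equality cases at once.

\begin{proposition}\label{prop:rigidity}
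If $2\gamma_z(\frac12)=\gamma_z(0)+\gamma_z(1)$ for almost every $z\in G$, then $f$ is simplicial exponential.
\end{proposition}

\begin{proof}
The set $G$ is open, and both sides are continuous on it, so the identity holds for every $z\in G$. Apply Theorem~\ref{thm:PL}(ii) to the integrands defining $\gamma_z(0)$, $\gamma_z(\frac12)$ and $\gamma_z(1)$. After a shift of $x$ we may drop the normalization $z_0=0$, and we obtain the following statement. Whenever $z_0,\dots,z_m\in\RR^n$ satisfy $\bigcap_i(a_iD-z_i)\neq\emptyset$, there are $v\in\RR^n$ and $c\in\RR$ with
\begin{equation}\label{eq:star}
 \sum_{i=0}^mV\Big(\frac{x+z_i}{a_i}\Big)=t\,V\Big(\frac{x-v}{t\sigma}\Big)+c\qquad\text{for all }x\in\RR^n .
\end{equation}
This statement is preserved if $V$ is translated or a constant is added to it. We may therefore assume that $V\ge0=V(0)$.

We first show that $V$ is positively homogeneous. Since $0\in\overline D$, the sets $a_iD$ are nested, and we may take all $z_i=0$. With $\theta_i=t\lambda_i\in(0,1)$, rescaling $x$ and $v$ turns \eqref{eq:star} into
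\[
 \sum_iV(\theta_ix)=t\,V(x-v)+c .
\]
Comparing minima gives $c=0$. By convexity $V(\theta_ix)\le\theta_iV(x)$, and $\sum_i\theta_i=t$, so $V(\cdot-v)\le V$. As $e^{-V(\cdot-v)}$ and $e^{-V}$ have the same integral, the two functions coincide. Hence
\[
 \sum_iV(\theta_ix)=\sum_i\theta_iV(x)\qquad\text{for all }x\in\RR^n .
\]
If $V(x)<\infty$, this forces $V(\theta_0x)=\theta_0V(x)$, so $V$ is linear on the segment $[0,x]$. If $V(\theta x)<\infty$ for $\theta=\max_i\theta_i$, then the left-hand side is finite, and so is $V(x)$. It follows that $C=\dom V$ is a convex cone and that $V$ is positively homogeneous, hence subadditive. Since $f$ is integrable, $V>0$ on $C\setminus\{0\}$.

Next take $z_0=0$ and $z_1=\dots=z_m=u$. Every $u\in\RR^n$ is admissible, because $D$ is a non-empty open cone. By homogeneity, \eqref{eq:star} becomes
\begin{equation}\label{eq:starstar}
 \lambda_0V(x)+(1-\lambda_0)V(x+u)=V(x-v)+c,
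\end{equation}
with $v$ and $c$ depending on $u$. Comparing domains, we find
\begin{equation}\label{eq:lattice}
 C\cap(C-u)=C+v .
\end{equation}

Suppose now that $u\in C$. Then \eqref{eq:lattice} says $C=C+v$, so $\pm v\in C$. Putting $x=v$ in \eqref{eq:starstar} gives $c=\lambda_0V(v)+(1-\lambda_0)V(v+u)$. Putting $x=v+y$ with $y\in C$ then shows that both inequalities
\[
 V(v+y)\le V(v)+V(y),\qquad V(v+u+y)\le V(v+u)+V(y)
\]
are equalities. The first one, with $y=-v$, yields $v=0$. The second one then states that $V(u+y)=V(u)+V(y)$ for all $u,y\in C$.

Consequently, $V|_C$ is the restriction of a linear functional $\ell$. The cone $C$ is closed because $V$ is lower semi-continuous, and it contains no line because $\ell>0$ on $C\setminus\{0\}$. By \eqref{eq:lattice} and Theorem~\ref{thm:yudin}, $C$ is generated by a basis $e_1,\dots,e_n$. We may scale this basis so that $\ell(e_j)=1$, which proves the claim.
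\end{proof}

\begin{proposition}\label{prop:master}
For $p>1$,
\begin{equation}\label{eq:master}
 \int g^p\ge\big(A^{-n}\Phi(t)\big)^{p-1}\,p^{-nm}\prod_{i=0}^m\Phi(t_i(p)),
\end{equation}
and for $0<p<1$ the opposite inequality holds. In both cases equality implies that $f$ is simplicial exponential, and equality holds for $f=e^{-(x_1+\dots+x_n)}\mathbf 1_{[0,\infty)^n}$.
\end{proposition}

\begin{proof}
For $p>1$, concavity gives
\[
 p\,\gamma_z(1)\ge(p-1)\gamma_z(0)+\gamma_z(p),
\]
and for $p<1$ it gives the opposite inequality. Exponentiate, integrate over $z$, and use Lemma~\ref{lem:rays}. If equality holds in \eqref{eq:master}, then $\gamma_z$ is affine on $[0,\max\{1,p\}]$ for almost every $z\in G$, and Proposition~\ref{prop:rigidity} applies.

For the standard exponential function we have $\widehat V(x,b)=V(x)$. Let $v(z)$ be the coordinatewise maximum of $-z_0,\dots,-z_m$. The integrand in $F$ is supported on $v(z)+[0,\infty)^n$, and
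\[
 F(b,z)=-n\log A-\sum_{i=0}^m\frac{V(v(z)+z_i)}{a_i}.
\]
The sum is finite and positively homogeneous in $z$. Hence every $\gamma_z$ is affine, and equality holds.
\end{proof}

\section{Proof of the main results}

We now prove Theorems~\ref{mthm:entropy} and~\ref{mthm:young} and their consequences. Convex bodies are treated in Section~\ref{sec:bodies}. Note that \eqref{eq:entropy} and \eqref{eq:young} are invariant under invertible affine changes of variables, and that \eqref{eq:young} is homogeneous in $f$. To see that equality holds for all simplicial exponential functions, it thus suffices to consider the standard one, for which $\Phi\equiv1$.

\begin{proof}[Proof of Theorem~\ref{mthm:entropy}]
We take $t=1$, so that $\Phi(t)=1$ and $t_i(s)=\lambda_i+(1-\lambda_i)s$. Note that $\sum_i(1-\lambda_i)=m$.

Let $p>1$. Since $\Phi$ is log-concave, $\Phi(t_i(p))\ge\Phi(p)^{1-\lambda_i}$. Proposition~\ref{prop:master} gives
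\[
 \int g^p\ge A^{-n(p-1)}p^{-nm}\Phi(p)^m=A^{-n(p-1)}\Big(\int f^p\Big)^m,
\]
which is \eqref{eq:entropy}. Equality forces equality in \eqref{eq:master}, so $f$ is simplicial exponential. For the standard exponential density both steps are equalities.

Now let $p=1$. For $z\in G$ put
\[
 d(z)=2\gamma_z(\tfrac12)-\gamma_z(0)-\gamma_z(1)\ge0 .
\]
If $\frac12\le s<1$, then concavity and Lemma~\ref{lem:rays} imply
\[
 \frac{\gamma_z(1)-\gamma_z(s)}{1-s}\le2\big(\gamma_z(1)-\gamma_z(\tfrac12)\big)=\log g(z)+n\log A-d(z).
\]
Equivalently,
\[
 e^{\gamma_z(s)}\ge g(z)\exp\Big((1-s)\big(d(z)-\log g(z)-n\log A\big)\Big).
\]
We integrate over $G$ and apply Jensen's inequality with respect to the probability measure $g(z)\,dz$. The entropy $h(Z)$ is finite, as $g$ is log-concave. By \eqref{eq:mass},
\[
 \frac1{1-s}\Big(-nm\log s+\sum_{i=0}^m\log\Phi(t_i(s))\Big)\ge\EE\,d(Z)+h(Z)-n\log A .
\]
Since $t_i(s)=1-(1-s)(1-\lambda_i)$, it follows from \eqref{eq:Phiprime} that the left-hand side tends to $nm-m(n-h(X_0))=m\,h(X_0)$ as $s\to1$. Therefore
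\begin{equation}\label{eq:deficit}
 h(Z)+\EE\,d(Z)\le m\,h(X_0)+n\log A .
\end{equation}
This proves \eqref{eq:entropy}. If equality holds there, then $d=0$ almost everywhere on $G$, and $f$ is simplicial exponential by Proposition~\ref{prop:rigidity}. Conversely, for such $f$ we let $p\downarrow1$ in the equality that we already have for $p>1$.
\end{proof}

\begin{remark}
The proof of \eqref{eq:deficit} also works if $X_0,\dots,X_m$ have different log-concave densities $f_0,\dots,f_m$. One uses the perspective of $-\log f_i$ in the $i$th term of $F$. Then $e^{\gamma_z(0)}=A^{-n}\int\prod_if_i^{\lambda_i}$, and the result is
\[
 h(Z)\le\sum_{i=0}^m(1-\lambda_i)h(X_i)+n\log A-\log\int\prod_{i=0}^mf_i^{\lambda_i}.
\]
For $m=1$ this corresponds to the Rogers--Shephard bound for $\vol_n(K-L)\vol_n(K\cap L)$.
\end{remark}

We next pass to arbitrary linear combinations, which covers the maps \eqref{eq:Psi}. For coefficients of one sign the statement and its proof are due to Cover and Zhang \cite{CZ}.

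\begin{corollary}\label{cor:linear}
If $X_1,\dots,X_k$ are independent with the same log-concave density on $\RR^n$ and $s\in\RR^k\setminus\{0\}$, then
\[
 h\Big(\sum_js_jX_j\Big)\le h(X_1)+n\log\sum_j|s_j| .
\]
\end{corollary}

\begin{proof}
Let $W=\sum_js_jX_j$, $a=\sum_{s_j>0}s_j$ and $b=\sum_{s_l<0}|s_l|$. Suppose that $a,b>0$. Then $W$ is a convex combination of the vectors $aX_j-bX_l$ with $s_j>0>s_l$, the weights being $s_j|s_l|/(ab)$. These vectors have a common log-concave density $g$. By Gibbs' inequality and the convexity of $-\log g$,
\[
 h(W)\le-\EE\log g(W)\le h(aX_1-bX_2),
\]
and Theorem~\ref{mthm:entropy} applies. If $b=0$ or $a=0$, we argue in the same way with the vectors $aX_j$ or $-bX_l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:young}]
Take all $a_i=1$, so that $g=g_m$, $\lambda_i=1/(m+1)$ and $A=m+1$. Choose $t=q$. Then $t\lambda_i=p/(m+p)<1$ and $t_i(p)=q$ for all $i$. The right-hand side of \eqref{eq:master} becomes
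\[
 \big((m+1)^{1-p}p^{-m}q^{m+p}\big)^n\Big(\int f^q\Big)^{m+p}=C_{m,p}^n\Big(\int f^q\Big)^{m+p}.
\]
All assertions now follow from Proposition~\ref{prop:master}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mcor:young}]
(i) We have $q=\frac m{m+p}\,p+\frac p{m+p}$ and $\int f=1$, so H\"older's inequality gives $(\int f^q)^{m+p}\le(\int f^p)^m$. Theorem~\ref{mthm:young} yields the asserted bound.

For optimality, let $f$ be the indicator function of a simplex $T$ of volume $1$, and let $\ell_0,\dots,\ell_n$ be the linear parts of its barycentric coordinates. Put
\[
 N(z)=\sum_{j=0}^n\max_{0\le i\le m}\big(-\ell_j(z_i)\big).
\]
This function is positively homogeneous and positive for $z\neq0$. The set $\bigcap_i(T-z_i)$ is a homothetic copy of $T$ with ratio $1-N(z)$ if $N(z)<1$, and it is a null set otherwise. Hence $g_m=(1-N)_+^n$. Integrating in polar coordinates and using $\int g_m=1$, we get
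\[
 \int g_m^p=\binom{nm+n}{nm}\Big/\binom{nm+np}{nm}.
\]
By Stirling's formula, the $n$th root of this number tends to $C_{m,p}$, while $h_p(X_0)=0$.

(ii) Put $c_k=4^k/(k+1)^{k+1}$, so that $c_1=1$ and $c_{k+1}=c_kC_{1,k+1}$. We show by induction that $\|f\|_{U^k}^{2^k}\ge c_k^n(\int f^{p_k})^{k+1}$ for all integrable log-concave $f$. For $k=1$ both sides equal $(\int f)^2$. The functions $f\cdot f(\cdot+y)$ are log-concave, so the induction hypothesis gives
\[
 \|f\|_{U^{k+1}}^{2^{k+1}}=\int\|f\cdot f(\cdot+y)\|_{U^k}^{2^k}\,dy\ge c_k^n\int\Big(\int f(x)^{p_k}f(x+y)^{p_k}\,dx\Big)^{k+1}dy .
\]
Apply Theorem~\ref{mthm:young} to $f^{p_k}$ with $m=1$ and $p=k+1$. Since $p_kq=p_{k+1}$, the right-hand side is at least $c_{k+1}^n(\int f^{p_{k+1}})^{k+2}$.

Equality in this step forces $f^{p_k}$, and thus $f$, to be simplicial exponential. Conversely, if $f$ is simplicial exponential, then so is every $f\cdot f(\cdot+y)$, and equality holds throughout by induction.
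\end{proof}

\section{Symmetric subsets of convex bodies -- proof of Theorem~\ref{mthm:symmetry}}\label{sec:bodies}

Write $\check u(x)=u(-x)$. If $u,w\in L^1\cap L^2$ are real-valued, then the Fourier transforms of $u*w$ and $u*\check w$ have the same modulus. Thus
\begin{equation}\label{eq:energy}
 \int(u*w)^2=\int(u*\check w)^2 .
\end{equation}
For indicator functions this is the familiar symmetry of the additive energy \cite{TV}. We combine it with a special case of Berwald's inequality, which was applied to covariograms by Gardner and Zhang \cite{GZ}. We include the short proof. Set
\[
 \beta_n=\binom{2n}n\Big/\binom{3n}n .
\]

\begin{lemma}\label{lem:berwald}
Let $u:\RR^n\to[0,\infty)$ be continuous and supported on a convex body, on which $u^{1/n}$ is concave. Then $\int u^2\ge\beta_n\,(\max u)\int u$.
\end{lemma}

\begin{proof}
We may assume that $\max u=u(0)=1$. For $0<\tau<1$ let $\nu(\tau)=\vol_n(\{u^{1/n}>\tau\})$. If $s<\tau$, then concavity gives $\frac{1-\tau}{1-s}\{u^{1/n}>s\}\subset\{u^{1/n}>\tau\}$. Hence $\nu(\tau)/(1-\tau)^n$ is non-decreasing. Chebyshev's integral inequality for the measure $\tau^{n-1}(1-\tau)^nd\tau$ yields
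\[
 \frac{\int u^2}{\int u}=\frac{\int_0^12\tau^{2n-1}\nu(\tau)\,d\tau}{\int_0^1\tau^{n-1}\nu(\tau)\,d\tau}\ge\frac{\int_0^12\tau^{2n-1}(1-\tau)^n\,d\tau}{\int_0^1\tau^{n-1}(1-\tau)^n\,d\tau}=\beta_n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:symmetry}]
Let $u_+=\mathbf 1_K*\mathbf 1_L$ and $u_-=\mathbf 1_K*\mathbf 1_{-L}$, that is, $u_\pm(z)=\vol_n(K\cap(z\mp L))$. Both functions have integral $\vol_n(K)\vol_n(L)$. By the Brunn--Minkowski inequality, Lemma~\ref{lem:berwald} applies to $u_-$. Together with \eqref{eq:energy} this gives
\[
 (\max u_+)\int u_+\ge\int u_+^2=\int u_-^2\ge\beta_n\,(\max u_-)\int u_- ,
\]
which is \eqref{eq:twobodies}. Taking $L=K$ shows that $\Delta(K)\ge\beta_n$. Moreover, $\beta_n\ge(16/27)^n$, since $\beta_0=1$ and
\[
 \frac{\beta_{n+1}}{\beta_n}=\frac{4(4n^2+4n+1)}{3(9n^2+9n+2)}>\frac{16}{27}.
\]

It remains to prove \eqref{eq:centroid}, which is trivial for $n=1$. Let $n\ge2$, put $N=n+1$, and consider the cone
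\[
 C=\{(x,\tau)\in\RR^N:\tau\ge0,\ x\in\tau K\}.
\]
For $w\in C$ let $r(w)=\vol_N(C\cap(w-C))$. The function $r^{1/N}$ is positively homogeneous, and it is concave on $C$ by the Brunn--Minkowski inequality. The point $w_0=(0,2)$ lies in the interior of $C$. Hence there is a linear functional $\ell$ with $r^{1/N}\le\ell$ on $C$ and equality at $w_0$.

For $\varepsilon>0$ put $y(x,\tau)=\ell(x,\tau)+\varepsilon\tau$, which is positive on $C\setminus\{0\}$, and let $f=e^{-y}\mathbf 1_C$ and $I=\int f$. Then
\[
 \int f^t=t^{-N}I,\qquad f*f=re^{-y},\qquad\int_Cre^{-2y}=\Big(\int f^2\Big)^2=4^{-N}I^2 .
\]
By \eqref{eq:energy} and Theorem~\ref{mthm:young} in $\RR^N$, with $m=1$, $p=2$ and $q=4/3$,
\[
 \int_Cr^2e^{-2y}=\int(f*\check f)^2\ge\Big(\frac{16}{27}\Big)^N\Big(\frac34\Big)^{3N}I^3=4^{-N}I^3 .
\]
On the other hand, $r\le y^N$ on $C$, and $r$ is homogeneous of degree $N$. Polar coordinates give
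\[
 \int_Cr^2e^{-2y}\le\int_Cr\,y^Ne^{-2y}=\frac{\Gamma(3N)}{2^N\Gamma(2N)}\int_Cre^{-2y}=\frac{\Gamma(3N)}{2^N\Gamma(2N)}\,4^{-N}I^2 .
\]
Thus $I\le2^{-N}\Gamma(3N)/\Gamma(2N)$. Since the centroid of $K$ is the origin, Jensen's inequality shows that
\[
 I=n!\int_Ky(x,1)^{-N}dx\ge n!\,\vol_n(K)\,y(0,1)^{-N}.
\]
As $\varepsilon\to0$, $y(0,1)^N$ tends to $2^{-N}r(w_0)$. We conclude that
\[
 r(w_0)\ge4^{n+1}\frac{n!\,(2n+1)!}{(3n+2)!}\vol_n(K).
\]

Finally, $r(w_0)=\int_0^2\vol_n(M_\tau)\,d\tau$, where $M_\tau=\tau K\cap(\tau-2)K$. The set $\frac12(M_\tau-M_\tau)$ is origin-symmetric and contained in $K$. By the Brunn--Minkowski inequality, $\vol_n(M_\tau)\le\vol_n(K\cap(-K))$. Therefore
\[
 \frac{\vol_n(K\cap(-K))}{\vol_n(K)}\ge\frac{2(2n+1)}{(3n+1)(3n+2)}\cdot\frac{4^n}{\binom{3n}n}.
\]
The first factor is at least $1/(3n)$ for $n\ge2$, and $\binom{3n}n\le(27/4)^n$. This proves \eqref{eq:centroid}.
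\end{proof}

\begin{proof}[Proof of Corollary~\ref{mcor:projection}]
By Theorem~\ref{mthm:symmetry}, $K$ contains a centrally symmetric convex body $M$ with $\vol_n(M)\ge(16/27)^n\vol_n(K)$. The projection body determines the even part of the surface area measure \cite{Sch14}, so the mixed volumes $V(K[n-1],M)$ and $V(L[n-1],M)$ coincide. Minkowski's first inequality and the monotonicity of mixed volumes give
\[
 \vol_n(L)^{(n-1)/n}\vol_n(M)^{1/n}\le V(L[n-1],M)=V(K[n-1],M)\le\vol_n(K),
\]
and the claim follows.
\end{proof}

\begin{remark}
If $K=L$ is a simplex, then equality holds in Lemma~\ref{lem:berwald} for $u_-$. The gap between $16/27$ and the conjectured base $2/e$ thus arises entirely from estimating $\max u_+$ by $\int u_+^2/\int u_+$.
\end{remark}

\end{document}
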